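# On unramified extensions with Galois group $\mathrm{PSL}(n,\mathbb F_{p^k})$

Claude

*Autonomous unpublished manuscript*

**Abstract**

Every finite group is expected to be the Galois group of an unramified extension of a quadratic field. We prove that for every $n\ge2$ and every prime $p$ there is a number field $K$ over which this holds for infinitely many of the groups $\mathrm{PSL}(n,\mathbb F_{p^k})$. These groups occur in tame extensions of $K$ with inertia groups of order at most $2$, and in unramified extensions of quadratic extensions of $K$. In particular, infinitely many simple groups of Lie type of bounded rank occur unramified over number fields of bounded degree. For $\mathrm{SL}(2,\mathbb F_{2^k})$ degree $4$ suffices.

The extensions come from automorphic forms that are Steinberg at $p$. The growth of $k$ comes from a $p$-adic congruence in the trace formula, which requires no large inertia group.

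## 1 Introduction

The first two sections recall the unramified inverse Galois problem, the known realizations of linear groups over large finite fields, and the Galois representations that we need. Our results are described in section 3 and proved in sections 7 and 8.

Throughout, $p$ is a fixed prime and we fix an isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$. We write $\varepsilon$ for the $p$-adic cyclotomic character, a bar for reduction modulo the maximal ideal of $\overline{\mathbb Z}_p$, and $\mathbb P$ for passage to $\mathrm{PGL}(n)$. An *unramified* extension of number fields is unramified at all places. Densities are natural densities, and "almost all" means outside a set of density $0$.

### 1.1 Unramified extensions of fields of small degree

Every finite group is the Galois group of an unramified extension of some number field. The difficulty is to keep the degree of that field small.

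**Question 1.1** ([K-N-S], Question 1) *Is every finite group the Galois group of an unramified extension of a quadratic field?*

The usual approach is to find a realization with small inertia groups and then apply Abhyankar's lemma.

**Definition 1.2** ([K-N-S]) *For a number field $K$ and a finite group $G$, let $e(K,G)$ be the least $e$ such that $K$ has a tame $G$-extension whose inertia groups all have order dividing $e$.*

For a nonabelian simple group $G$, Question 2 of [K-N-S] asks whether $e(\mathbb Q,G)=2$.

Question 1.1 has a positive answer for the alternating groups ([U], [Y]). The simple groups of Lie type for which $e(\mathbb Q,G)=2$ is proved in [K-R-S] and [K-N-S] are $\mathrm{PSL}(2,\mathbb F_q)$ for $q=5,7,11$, $\mathrm{PSL}(3,\mathbb F_3)$ and $\mathrm{PSp}(6,\mathbb F_2)$. König answered Question 1.1 for $\mathrm{SL}(2,\mathbb F_7)$ and $\mathrm{SL}(2,\mathbb F_5)$ ([Ko1], [Ko2]). In [Ko1] he also treats infinitely many $\mathrm{SL}(2,\mathbb F_p)$, allowing ramification at $p$.

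As far as we know, no infinite family of simple groups of Lie type of bounded rank was known to occur unramified over fields of bounded degree.

### 1.2 Linear groups over large finite fields

Wiese [Wi] realized infinitely many $\mathrm{PSL}(2,\mathbb F_{p^k})$ over $\mathbb Q$ for each $p$, and Khare, Larsen and Savin [K-L-S] extended this to symplectic groups. Following Khare and Wintenberger [K-W], they make $k$ large by prescribing an inertia group of large prime order. The ramification indices therefore grow with $k$, and the wild ramification at $p$ is not controlled either.

Without large inertia groups it is harder to show that $k$ grows at all. Mohyla and Wiese [M-W] raise this question for newforms of prime level and study it numerically.

## 2 The Galois representations

### 2.1 Newforms of level $2N$

Here $p=2$. Let $N$ be an odd prime and $f$ a newform of weight $2$ for $\Gamma_0(2N)$. Its $2$-adic representation has determinant $\varepsilon$ and is unramified outside $2N$. For $\ell\nmid2N$, the Frobenius at $\ell$ has characteristic polynomial $X^2-a_\ell X+\ell$.

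The abelian variety of $f$ has purely toric reduction at $2$ and at $N$ ([D-R]). On the decomposition groups at these primes, the representation is an extension of $\eta$ by $\eta\varepsilon$ with $\eta^2=1$. Let
$$\bar\rho_f:G_{\mathbb Q}\to\mathrm{SL}(2,\overline{\mathbb F}_2)$$
be the semisimplified reduction. The images of these two decomposition groups consist of unipotent matrices. Hence:

$(\ast)$ *Under $\bar\rho_f$, the decomposition groups at $2$ and $N$ map onto elementary abelian $2$-groups.*

### 2.2 Definite unitary groups

Let $F$ be a quartic CM field with complex conjugation $c$, and suppose that $F/F^+$ is unramified at all finite places. Let $G$ be the unitary group of the form $\sum_{i=1}^n x_ix_i^c$. It is a reductive group over $\mathcal O_{F^+}$, compact at infinity.

If $u$ is a prime of $F$ split over $F^+$, the inclusion $G(F^+)\subset \mathrm{GL}(n,F)$ identifies the local group below $u$ with $\mathrm{GL}(n,F_u)$. We write $\pi_u$ for the corresponding component of an automorphic representation $\pi$ of $G$.

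**Theorem 2.1** *Let $\pi$ be trivial at infinity, unramified at the inert places, and supercuspidal at some split prime. Then $\pi_u$ is generic for every split $u$, and there is a continuous representation $\rho:G_F\to\mathrm{GL}(n,\overline{\mathbb Q}_p)$ such that:*

1. *$\rho^c\cong\rho^\vee\otimes\varepsilon^{1-n}$, and $\rho$ is unramified at the inert primes not dividing $p$;*
2. *$\rho$ is de Rham above $p$, with Hodge–Tate weights $0,1,\dots,n-1$ (where $\varepsilon$ has weight $-1$);*
3. *for every split $u$, including those above $p$, the Frobenius-semisimplified Weil–Deligne representation of $\rho$ at $u$ corresponds to $\pi_u\otimes|\det|^{(1-n)/2}$ under the local Langlands correspondence.*

Indeed, $\pi$ has a base change to $\mathrm{GL}(n)/F$ by [L], Corollaire 5.3, and the supercuspidal component makes it cuspidal. The assertions about $\rho$ are then [B-G-G-T], Theorem 2.1.1, together with [Ca1] and [Ca2]. We write $\bar\rho$ for the reduction of a stable lattice in $\rho$.

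## 3 Statement of purpose

We will prove two results.

- Fix $k_0$. For almost all primes $N$, the field $\mathbb Q(i,\sqrt{2N})$ has an unramified extension with group $\mathrm{SL}(2,\mathbb F_{2^k})$ for some $k>k_0$ (theorem 7.1).
- For every $n\ge2$ and every $p$ there is a number field $K$ with $e(K,\mathrm{PSL}(n,\mathbb F_{p^k}))\le2$ for infinitely many $k$. For every $k_0$, almost all the fields $K(\sqrt d)$ have an unramified extension with one of these groups and $k>k_0$ (theorem 8.3 and corollary 8.4).

Both proofs use forms of minimal weight that are Steinberg at $p$. Their projective residual representations become trivial over one fixed extension of $\mathbb Q_p$, whatever the field of coefficients. The level varies at a single prime $N$, where inertia has order at most $2$.

It remains to show that the images grow. If they did not, the traces of certain powers of a Hecke operator would be $p$-adically close to the dimension of the space. The trace formula turns this into a $p$-adic condition on $N$ that almost no prime satisfies. The argument is a $p$-adic counterpart of Serre's use of the trace formula in [S] to find Hecke fields of large degree.

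## 4 Classification of subgroups

We need the following consequences of the work of Dickson [Di] and Wagner [Wa]. A *homology* is a matrix conjugate to $\mathrm{diag}(\zeta,1,\dots,1)$ with $\zeta\ne1$.

**Theorem 4.1** (Dickson) *A finite irreducible subgroup of $\mathrm{SL}(2,\overline{\mathbb F}_2)$ is either dihedral of order twice an odd number, or conjugate to $\mathrm{SL}(2,\mathbb F_{2^k})$ with $k\ge2$.*

**Theorem 4.2** (Dickson for $n=2$, Wagner for $n\ge3$) *Let $H\subset\mathrm{GL}(n,\overline{\mathbb F}_p)$ be finite, irreducible, primitive, and generated by homologies of prime order $r\ge7$. Then, after conjugation, one of the following holds for some power $q$ of $p$:*

a) *$\mathrm{PSL}(n,\mathbb F_q)\subseteq\mathbb P(H)\subseteq\mathrm{PGL}(n,\mathbb F_q)$;*

b) *$n\ge3$ and $\mathrm{PSU}(n,\mathbb F_q)\subseteq\mathbb P(H)\subseteq\mathrm{PGU}(n,\mathbb F_q)$.*

Remark: The exceptional groups in these classifications have no element of prime order $r\ge7$. Homologies were used in inverse Galois theory by Völklein [V].

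## 5 Local types and the action of inertia

Let $v$ be a rational prime. We use two families of characters of $\mathrm{GL}(n,\mathbb F_v)$.

Let $T\cong\mathbb F_{v^n}^*$ be an elliptic maximal torus. For a character $\theta$ of $T$, put
$$C(\theta)=(-1)^{n-1}R_T(\theta),$$
where $R_T(\theta)$ is the virtual character of Deligne and Lusztig [D-L]. It has positive degree. If $\theta$ is *regular*, meaning that $\theta,\theta^v,\dots,\theta^{v^{n-1}}$ are distinct, then $C(\theta)$ is irreducible and cuspidal.

Let $P$ be the subgroup of matrices with last row $(0,\dots,0,a)$. For a character $\theta$ of $\mathbb F_v^*$, let $J(\theta)$ be induced from the character $\theta(a)$ of $P$. Counting fixed lines gives
$$J(\theta)(g)=\sum_{a\in\mathbb F_v^*}\theta(a)\,\frac{v^{\dim\ker(g-a)}-1}{v-1}.\qquad(5.1)$$

Let $\tau$ be an irreducible smooth representation of $\mathrm{GL}(n,\mathbb Q_v)$. The group $\mathrm{GL}(n,\mathbb F_v)$ acts on the vectors of $\tau$ fixed by the first congruence subgroup of $\mathrm{GL}(n,\mathbb Z_v)$. We write $\langle\sigma,\tau\rangle$ for the inner product of a virtual character $\sigma$ with this representation. If $\theta$ is regular and $\langle C(\theta),\tau\rangle\ne0$, then $\tau$ is supercuspidal of level zero.

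In the next two lemmas $\pi$ and $\rho$ are as in theorem 2.1, $v$ splits completely in $F$, and $u\mid v$.

**Lemma 5.1** *Suppose that $v\ne p$.*

a) *If $\theta$ is regular and $\langle C(\theta),\pi_u\rangle\ne0$, then $I_u$ acts in $\rho$ through the $n$ tame characters $\theta^{v^j}$, and Frobenius permutes their eigenlines cyclically.*

b) *If $\langle J(\theta),\pi_u\rangle\ne0$, then $\rho$ is tame at $u$. The group $\rho(I_u)$ has a topological generator $g$ such that $\mathrm{rank}(g-1)\le1$ and $\det g$ has the same order as $\theta$.*

c) *Let $\mathrm{Iw}$ be the standard Iwahori subgroup and $U=[\mathrm{Iw}\,\mathrm{diag}(v,1,\dots,1)\,\mathrm{Iw}]$. If $\pi_u^{\mathrm{Iw}}\ne0$, then $\rho(I_u)$ is unipotent. Every eigenvalue of $U$ on $\pi_u^{\mathrm{Iw}}$ is an eigenvalue in $\rho$ of any lift of the geometric Frobenius, and so is a $p$-adic unit.*

*Proof.* We use part 3 of theorem 2.1. Assertion a) is the description of the local correspondence in level zero ([B-H]).

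In b), Frobenius reciprocity gives a vector on which the preimage of $P$ acts through $\theta(a)$. Hence the central character of $\pi_u$ is $\theta$ on units, and $\pi_u$ has conductor exponent at most $1$ by [J-P-S]. The Artin conductor exponent of $\rho$ at $u$ is then at most $1$. So $\rho$ is tame, and $I_u$ fixes a hyperplane pointwise.

In c), $\pi_u$ is a subquotient of the normalized induction of unramified characters $\chi_1,\dots,\chi_n$. The space $\pi_u^{\mathrm{Iw}}$ maps isomorphically to the Jacquet module ([Cs]), so the eigenvalues of $U$ are among the $v^{(n-1)/2}\chi_i(v)$. These are the Frobenius eigenvalues. ∎

**Lemma 5.2** *There is a finite extension $\Lambda/\mathbb Q_p$, depending only on $n$ and $p$, with the following property. If $v=p$, then $\langle C(1),\pi_u\rangle$ is $0$ or $1$. When it is $1$, the representation $\mathbb P(\bar\rho)$ is trivial on $G_\Lambda\subseteq G_{F_u}$.*

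*Proof.* Being generic, $\pi_u$ is parabolically induced from an essentially square-integrable representation ([Z], Theorem 9.7). Suppose the parabolic subgroup is proper. Then the associated representation of $\mathrm{GL}(n,\mathbb F_p)$ is Harish-Chandra induced from a proper split Levi subgroup. Such a Levi subgroup contains no conjugate of $T$, so the inner product with $R_T(1)$ vanishes by the Mackey formula.

Suppose now that $\pi_u$ is essentially square-integrable and that the inner product is nonzero. All constituents of $R_T(1)$ have vectors fixed by a Borel subgroup, so $\pi_u^{\mathrm{Iw}}\ne0$. Thus $\pi_u$ is an unramified twist of the Steinberg representation. The associated representation of $\mathrm{GL}(n,\mathbb F_p)$ is then the finite Steinberg representation, whose inner product with $C(1)$ is $1$.

In this case $\rho$ is semistable at $u$, and its monodromy operator $\mathbf N$ has rank $n-1$. The crystalline Frobenius has eigenvalues $a,pa,\dots,p^{n-1}a$, and the first $j$ of them occur on $\ker\mathbf N^j$. Comparing the Newton and Hodge numbers of the whole module shows that $a$ is a unit.

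The Newton number of $\ker \mathbf N^j$ is therefore $0+1+\dots+(j-1)$. Its Hodge number is at least this large, so weak admissibility forces equality. By [C-F], these submodules correspond to subrepresentations. Hence $\rho|_{G_{F_u}}$ is triangular with diagonal
$$\eta,\ \eta\varepsilon^{-1},\ \dots,\ \eta\varepsilon^{1-n}$$
for a single unramified character $\eta$.

Over $\Lambda_0=\mathbb Q_p(\mu_p)$, the representation $\mathbb P(\bar\rho)$ thus takes values in the unitriangular group. This group has a normal series of length $n-1$ with abelian quotients of exponent $p$. Let $\Lambda_{j+1}$ be the maximal abelian extension of exponent $p$ of $\Lambda_j$, which is finite by local class field theory. Then $\Lambda=\Lambda_{n-1}$ has the required property. ∎

## 6 On the density of the levels with small image

Let $F$ be any number field and $\mathcal P$ a set of primes of degree one of $F$. Suppose that for each $w\in\mathcal P$ we are given a finite multiset $A_w$ of elements of $\overline{\mathbb Z}_p^{\,*}$ whose power sums
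$$s_m(w)=\sum_{\alpha\in A_w}\alpha^m\qquad(m\ge0)$$
are rational numbers.

**Condition T.** *There are integers $\delta,h\ge1$ and a finite set $M\subset\mathbb Q^*$ with the following property. For each $m\ge1$ there is a finite Galois extension $E_m/F$ whose group has exponent dividing $h$, and for each conjugacy class $\mathcal C$ of this group there is a polynomial $P_{m,\mathcal C}\in\mathbb Q[X]$ of degree $\delta$ with leading coefficient in $M$, such that*
$$s_0(w)-s_m(w)=P_{m,\mathrm{Frob}\,w}(\mathrm{N}w)$$
*for all but finitely many $w\in\mathcal P$.*

**Proposition 6.1** *Assume condition T. For every $e\ge1$, the set of $w\in\mathcal P$ such that $\bar\alpha^e=1$ for all $\alpha\in A_w$ has density $0$.*

*Proof.* Let $w$ belong to this set. The polynomial $Q(X)=\prod_{\alpha\in A_w}(1-\alpha^eX)$ has rational coefficients by Newton's identities. These coefficients are $p$-integral, and $Q\equiv(1-X)^{s_0(w)}\pmod p$. Hence $Q/(1-X)^{s_0(w)}$ lies in $1+pX\mathbb Z_p[[X]]$, and
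$$\log\frac{Q(X)}{(1-X)^{s_0(w)}}=\sum_{i\ge1}\frac{s_0(w)-s_{ei}(w)}{i}\,X^i\ \in\ p\,\mathbb Z_p[[X]].$$

Fix a large $j$ and put $m=ep^j$. The coefficient of $X^{p^j}$ gives a case of the classical Gauss congruences for power sums:
$$s_0(w)-s_m(w)\in p^{j}\mathbb Z_p.$$

Let $a$ be the largest integer such that $\delta a+v_p(\mu)\le j$ for all $\mu\in M$, and let $\mathcal C=\mathrm{Frob}\,w$. Apart from finitely many $w$, some root $\xi\in\overline{\mathbb Q}_p$ of $P_{m,\mathcal C}$ satisfies $v_p(\mathrm Nw-\xi)\ge a$. So $\mathrm Nw$ lies in a set of at most $\delta$ classes modulo $p^a$, and this set depends only on $\mathcal C$.

Apply the Chebotarev density theorem to $E_m(\mu_{p^a})/F$. The upper density of the primes $w$ under consideration is at most
$$\frac{\delta}{[E_m(\mu_{p^a}):E_m]}=\frac{\delta\,[E_m\cap F(\mu_{p^a}):F]}{[F(\mu_{p^a}):F]}\le\frac{\delta h^2}{[F(\mu_{p^a}):F]}.$$
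The last inequality holds because $\mathrm{Gal}(F(\mu_{p^a})/F)$ is abelian and generated by two elements. As $j\to\infty$ we have $a\to\infty$, so the bound tends to $0$. ∎

## 7 Determination of the images: the case $n=p=2$

### 7.1 The trace formula

Fix a prime $\ell\equiv1\pmod 8$. For an odd prime $N\ne\ell$, let $A_N$ consist of the two roots $\alpha_f,\beta_f$ of $X^2-a_\ell X+\ell$, as $f$ runs over the newforms of weight $2$ for $\Gamma_0(2N)$.

There are no cusp forms of weight $2$ and level $1$ or $2$. So for $(r,2N)=1$ the trace of $T_r$ on the new space is its trace in level $2N$ minus twice its trace in level $N$. For odd $r$ and $N>4r$, the Eichler–Selberg formula (recalled in [S], section 4) gives
$$\mathrm{tr}\big(T_r\mid S_2^{\rm new}(\Gamma_0(2N))\big)=c_r(N)+\begin{cases}(N+1)/12&\text{if $r$ is a square,}\\0&\text{otherwise.}\end{cases}$$
Here $c_r(N)\in\mathbb Q$ depends on $N$ only through the symbols $\big(\frac{t^2-4r}{N}\big)$ with $t^2<4r$.

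For $m\ge2$ we have $\alpha_f^m+\beta_f^m=a_{\ell^m}-\ell a_{\ell^{m-2}}$. It follows that condition T holds with
$$F=\mathbb Q,\qquad \delta=1,\qquad h=2,\qquad M=\{1/6,\ (\ell+1)/12\}.$$
The first leading coefficient occurs for odd $m$ and the second for even $m$.

Fix $k_0\ge1$ and put $e=\prod_{k\le k_0}(2^{2k}-1)$. By proposition 6.1, for almost all $N$ there is a newform $f$ with a root $\alpha_f$ such that $\bar\alpha_f^{\,e}\ne1$. Take such $N$ and $f$, and suppose also that $\big(\frac N\ell\big)=-1$.

### 7.2 Reducible and dihedral representations

Suppose that $\bar\rho_f$ is reducible. It is then a sum of two characters of odd order. By $(\ast)$ these are unramified, hence trivial. This contradicts $\bar\alpha_f\ne1$.

Suppose that the image is dihedral. Then $\bar\rho_f$ is induced from a nontrivial character of odd order of a quadratic field unramified outside $2N\infty$. By $(\ast)$ this character is unramified. The fields $\mathbb Q(i)$ and $\mathbb Q(\sqrt{\pm2})$ have class number one, so the quadratic field is $\mathbb Q(\sqrt{\pm N})$ or $\mathbb Q(\sqrt{\pm2N})$.

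The prime $\ell$ is inert in all four of these fields. Thus $\bar\rho_f(\mathrm{Frob}\,\ell)$ is an involution, and again $\bar\alpha_f=1$, a contradiction.

### 7.3 Conclusion

By theorem 4.1, the image is conjugate to $\mathrm{SL}(2,\mathbb F_{2^k})$ with $k\ge2$. Since $\bar\alpha_f\in\mathbb F_{2^{2k}}$ and $\bar\alpha_f^{\,e}\neq1$, we have $k>k_0$.

**Theorem 7.1** *Fix $k_0$. For almost all primes $N$ there are $k>k_0$ and a Galois extension $L/\mathbb Q$ with group $\mathrm{SL}(2,\mathbb F_{2^k})$ such that:*

a) *$L(\zeta_8)/\mathbb Q(\zeta_8)$ has the same group, is unramified outside $N$, and has inertia groups of order at most $2$;*

b) *for every squarefree integer $d$ divisible by $2N$, the extension $L(i,\sqrt d)/\mathbb Q(i,\sqrt d)$ has the same group and is unramified.*

*Proof.* The primes $N$ that are squares modulo each of $j$ given primes $\ell\equiv1\pmod8$ have density $2^{-j}$. Since $j$ is arbitrary, the preceding argument applies to almost all $N$.

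Let $L$ be the field cut out by $\bar\rho_f$. Its group is simple and nonabelian, so an abelian base change does not alter it.

By $(\ast)$, the completions of $L$ at $2$ lie in
$$\Omega=\mathbb Q_2(\sqrt{-1},\sqrt2,\sqrt5).$$
The field $\Omega$ is obtained by adjoining $\sqrt5$ to $\mathbb Q_2(\zeta_8)$, and also by adjoining $\sqrt 5$ to $\mathbb Q_2(i,\sqrt d)$. So it is unramified over both.

At $N$ the inertia group is a $2$-group, hence tame and cyclic, and by $(\ast)$ it has order at most $2$. By Abhyankar's lemma it becomes trivial on adjoining $\sqrt d$. Finally, both base fields are totally imaginary. ∎

A set of primes of positive density has a divergent sum of reciprocals. So almost all squarefree integers have a divisor in such a set, and we obtain:

**Corollary 7.2** *For infinitely many $k$, the group $\mathrm{SL}(2,\mathbb F_{2^k})$ is the Galois group of an unramified extension of a quadratic extension of $\mathbb Q(i)$. Given $k_0$, the field $\mathbb Q(i,\sqrt d)$ has such an extension with $k>k_0$ for almost all even squarefree $d$.*

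## 8 Determination of the images: arbitrary $n$ and $p$

### 8.1 Choice of the field and of the auxiliary primes

Fix an odd prime $\ell\ne p$ and two distinct primes $q_0,q_2\equiv-1\pmod{8p\ell}$. Put $F_0=\mathbb Q(\sqrt{-q_0})$. By the Chebotarev density theorem there is an integer $b\equiv1\pmod{8p\ell}$ of $F_0$ whose norm $q_1=bb^c$ is a prime that splits in $F_0$. We take
$$F=\mathbb Q(\sqrt{-q_0},\sqrt{-q_1q_2}).$$

The discriminants $-q_0$ and $-q_1q_2$ are coprime and congruent to $1$ modulo $8p\ell$. Hence $F/F^+$ is unramified at the finite places, the primes $2,p,\ell$ split completely in $F$, and the only roots of unity in $F$ are $\pm1$.

The elements $b$ and $b^c$ are squares at the primes above $2p\ell$. They have even valuation at every prime of $F$, because the primes above $q_1$ ramify in $F/F_0$.

Moreover, $-1,b,b^c$ are independent in $F^*/F^{*2}$. Indeed, a product of them is a unit at $q_2$, so if it is a square in $F$ it is a square in $F_0$. In $F_0$ they are independent, as one sees from the valuations above $q_1$ and from $i\notin F_0$.

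Next choose distinct primes $r_0,r_1,r_2$, larger than $n$ and than $p\ell q_0q_1q_2$, such that:

- $r_0\equiv1\pmod n$;
- the order of $p$ modulo $r_1$ is odd;
- the order of $p$ modulo $r_2$ is divisible by $2n$.

The last two exist by Zsigmondy's theorem.

Let $\mathcal H$ be the compositum of the extensions of $F$ of degree at most $n$ that are unramified outside $p\ell$. It is finite by Hermite's theorem, Galois over $\mathbb Q$, and unramified at $r_0$. We can therefore choose a prime $s\nmid 2p\ell$ that splits completely in $\mathcal H$ and has order $n$ modulo $r_0$. This is the device of [K-W] and [K-L-S], except that here $r_0$ stays fixed.

Choose also a prime $t\nmid 2p\ell s$ that splits completely in $F(\mu_{r_1r_2})$. Fix primes $\lambda,\mathfrak s,\mathfrak t$ of $F$ above $\ell,s,t$, and primes $\mathfrak p_1,\mathfrak p_2$ of $F$ above the two primes of $F^+$ dividing $p$.

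Only the following prime will vary. Let $\mathcal P$ be the set of primes $w$ of $F$ such that:

- $N=\mathrm Nw$ is a prime not dividing $2p\ell stq_0q_1q_2$;
- $-1$ and $b^c$ are squares modulo $w$, and $b$ is not.

The set $\mathcal P$ has density $1/8$.

**Lemma 8.1** *Let $w\in\mathcal P$. A quadratic extension of $F$ that is unramified outside $2p\ell ww^c$ is unramified at $w$ and at $w^c$.*

*Proof.* Write the extension as $F(\sqrt a)$. The Hilbert symbol $(a,b)_u$ is trivial at the infinite places, at the primes above $2p\ell$, and at $w^c$, because $b$ is a square at all these places. At any other prime $u\ne w$ it is trivial because $u$ is odd and both $a$ and $b$ have even valuation.

By the product formula, $(a,b)_w=1$. Since $b$ is a nonsquare unit at $w$, the valuation of $a$ at $w$ is even. The same argument with $b^c$ applies to $w^c$. ∎

### 8.2 The trace formula

Let $\kappa$ be the quadratic character of $\mathbb F_N^*$ if $p$ is odd, and the trivial character if $p=2$. To the primes of $\Sigma=\{\mathfrak p_1,\mathfrak p_2,\mathfrak s,\mathfrak t,w\}$ we attach the virtual characters
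$$\sigma_{\mathfrak p_1}=\sigma_{\mathfrak p_2}=C(1),\qquad \sigma_{\mathfrak s}=\sum_{\mathrm{ord}\,\theta=r_0}C(\theta),\qquad \sigma_{\mathfrak t}=\sum_{\mathrm{ord}\,\theta=r_1r_2}J(\theta),\qquad \sigma_w=J(\kappa).$$
They are integer-valued and satisfy $\sigma_u(-1)=\sigma_u(1)>0$. The characters $\theta$ in $\sigma_{\mathfrak s}$ are regular, by the choice of $s$.

Consider the automorphic representations $\pi$ of $G$ that are trivial at infinity, have $\pi_\lambda^{\mathrm{Iw}}\ne0$, and have a $G(\mathcal O_v)$-fixed vector at each finite place $v$ of $F^+$ not below $\Sigma\cup\{\lambda\}$. If $m(\pi)$ is the automorphic multiplicity, put
$$\nu(\pi)=m(\pi)\prod_{u\in\Sigma}\langle\sigma_u,\pi_u\rangle.$$
Let $\Pi_w$ be the finite set of those $\pi$ with $\nu(\pi)\ne0$.

Each $\pi\in\Pi_w$ is supercuspidal at $\mathfrak s$, so theorem 2.1 applies to it. By lemma 5.2, $\nu(\pi)>0$. Let $A_w$ be the multiset of the eigenvalues of $U$ on $\pi_\lambda^{\mathrm{Iw}}$ for $\pi\in\Pi_w$, each $\pi$ being counted $\nu(\pi)$ times. By lemma 5.1 c), these eigenvalues are $p$-adic units.

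**Lemma 8.2** *The multisets $A_w$ have rational power sums and satisfy condition T with $\delta=n-1$ and $h=(2n)!$.*

*Proof.* Let $\mathcal K$ be the product of $\mathrm{Iw}$ at $\lambda$ and of the groups $G(\mathcal O_v)$ at the other finite places. Give each factor volume $1$. Let $\varpi$ be the element $\mathrm{diag}(\ell,1,\dots,1)$ at $\lambda$, so that $U^m=[\mathrm{Iw}\,\varpi^m\mathrm{Iw}]$.

Apply the trace formula for the compact quotient $G(F^+)\backslash G(\mathbb A_f)$ to the product of $\prod_{u\in\Sigma}\sigma_u$ with the characteristic function of $\mathcal K\varpi^m\mathcal K$. This function is invariant under conjugation by $\mathcal K$, so
$$s_m(w)=\sum_x\frac1{|\Gamma_x|}\ \sum_{\gamma\in G(F^+)\cap x\mathcal K\varpi^m\mathcal Kx^{-1}}\ \prod_{u\in\Sigma}\sigma_u(x^{-1}\gamma x).\qquad(8.1)$$
Here $x$ runs over representatives of $G(F^+)\backslash G(\mathbb A_f)/\mathcal K$, and $\Gamma_x=G(F^+)\cap x\mathcal Kx^{-1}$. In particular $s_m(w)$ is rational.

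For fixed $m$, the pairs $(x,\gamma)$ form a finite set that does not depend on $w$. Only the factor $\sigma_w$ depends on $w$.

Each $\gamma$ is a unitary matrix, hence diagonalizable. For all but finitely many $w$, its reduction is diagonalizable over $\overline{\mathbb F}_N$, with eigenvalues of the same multiplicities. By (5.1), $\sigma_w(x^{-1}\gamma x)$ is then a polynomial in $N$, determined by the Frobenius class of $w$ in the splitting field of $\det(X^2-\gamma)$ over $F$. The Galois group of this field has exponent dividing $(2n)!$, and so does that of any compositum of such fields. If $\gamma$ is not scalar, the polynomial in $N$ has degree at most $n-2$.

For $m\ge1$ no scalar occurs in (8.1), because of the elementary divisors at $\lambda$. For $m=0$ the scalars that occur are units of absolute value one at every infinite place, so they are $\pm1$. For them $\sigma_w(\pm1)=1+N+\dots+N^{n-1}$.

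Thus $s_0(w)-s_m(w)$ is given by polynomials in $N$ of degree $n-1$, all with the leading coefficient
$$2\prod_{u\in\Sigma\smallsetminus\{w\}}\sigma_u(1)\,\sum_x|\Gamma_x|^{-1}>0.\qquad∎$$

### 8.3 Reducible and imprimitive representations

Let $w\in\mathcal P$ and $\pi\in\Pi_w$, and put $\Gamma=\bar\rho(G_F)$. By lemma 5.1 and part 1 of theorem 2.1, the ramification of $\bar\rho$ away from $p$ is tame and is confined to the primes in the following table.

| primes | generator of the image of inertia |
|---|---|
| $\lambda,\lambda^c$ | a unipotent element, of order dividing $p^n$ |
| $\mathfrak s,\mathfrak s^c$ | an element of order $r_0$ with $n$ distinct eigenvalues |
| $\mathfrak t,\mathfrak t^c$ | a homology of order $r_1r_2$ |
| $w,w^c$ | an element $g$ with $g^2=1$ and $\mathrm{rank}(g-1)\le1$ |

The Frobenius at $\mathfrak s$ permutes the $n$ eigenlines of inertia cyclically. So $\bar\rho$ is irreducible, even on the decomposition group at $\mathfrak s$.

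Suppose that $\Gamma$ permutes the summands of a decomposition $V_1\oplus\dots\oplus V_j$ with $j>1$. Let $\varphi:G_F\to S_j$ be this action. It is transitive, so the $V_i$ have equal dimensions. Since $r_0,r_1,r_2>n$, the action $\varphi$ is unramified outside $p\ell ww^c$.

Let $g$ generate the image of inertia at $w$ or at $w^c$, and suppose that $g$ moves some $V_i$. Then $g-1$ is injective on $V_i$, so the summands are lines. Each $2$-cycle of the permutation induced by $g$ contributes $1$ to the rank of $g-1$, so this permutation is a transposition. The quadratic character $\mathrm{sgn}\circ\varphi$ then contradicts lemma 8.1.

Hence $\varphi$ is unramified outside $p\ell$, and it factors through $\mathrm{Gal}(\mathcal H/F)$. It is therefore trivial on the decomposition group at $\mathfrak s$. This contradicts the irreducibility of that group. We conclude that $\Gamma$ is primitive.

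### 8.4 The unitary case and the determinant

Let $H$ be the normal closure in $\Gamma$ of a homology of order $r_1$. Since $\Gamma$ is primitive, Clifford's theorem shows that $H$ acts isotypically. A homology has a simple eigenvalue, so $H$ is irreducible. It is also primitive, because it is generated by elements of prime order greater than $n$. Thus theorem 4.2 applies to $H$.

Suppose that case b) holds. Then some matrix with eigenvalues $z\zeta,z,\dots,z$, where $\zeta$ has order $r_1$, is unitary. Its eigenvalues are permuted by $y\mapsto y^{-q}$. Since $n\ge3$, both $z$ and $z\zeta$ are fixed, and so $r_1\mid q+1$. This is impossible, because $p$ has odd order modulo $r_1$.

So case a) holds, say with $q=p^k$. The group $\mathrm{PSL}(n,\mathbb F_q)$ is simple, since the presence of an element of order $r_1$ excludes $n=2$, $q\le3$. It is the derived group of $\mathbb P(H)$, so $\Gamma$ normalizes $\mathrm{SL}(n,\mathbb F_q)$, and hence also its $\mathbb F_q$-span $M_n(\mathbb F_q)$. By the Skolem–Noether theorem,
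$$\mathrm{PSL}(n,\mathbb F_q)\subseteq\mathbb P(\Gamma)\subseteq\mathrm{PGL}(n,\mathbb F_q).\qquad(8.2)$$

Let $\psi:G_F\to\mathbb F_q^*/\mathbb F_q^{*n}$ be the character obtained from (8.2) by taking the quotient by $\mathrm{PSL}(n,\mathbb F_q)$. We claim that $\psi$ is unramified at $w$ and at $w^c$.

- If $p=2$, this holds because $\psi$ has odd order.
- If $p$ is odd and $n=2$, then $\psi$ has order at most $2$. It is therefore unramified above $s$ and $t$, and lemma 8.1 applies.
- If $p$ is odd and $n\ge3$, a scalar multiple of a homology that lies in $\mathrm{GL}(n,\mathbb F_q)$ has its eigenvalues in $\mathbb F_q$. Applied to a homology of order $r_2$, this gives $r_2\mid q-1$, so $2n\mid k$. Then $q-1$ is divisible by the $2$-part of $2n$, so $-1$ is an $n$-th power in $\mathbb F_q$. Inertia at $w$ or $w^c$ is generated projectively by a matrix with eigenvalues $-z,z,\dots,z$ in $\mathbb F_q$, and its determinant $-z^n$ is an $n$-th power.

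### 8.5 Conclusion

Let $S$ be the set of primes of $F$ above $p\ell st$. Choose a finite Galois extension $K/F$ such that:

1. its completions above $p$ contain the field $\Lambda$ of lemma 5.2;
2. its ramification indices at the other primes of $S$ are divisible by $p^nr_0r_1r_2$;
3. it contains every cyclic extension of $F$ of degree dividing $n$ that is unramified outside $S$.

The first two conditions can be met by Krasner's lemma, and the third involves only finitely many fields. The field $K$ does not depend on $w$ or on $\pi$.

**Theorem 8.3** *Let $n\ge2$ and let $p$ be a prime. There are a number field $K$ and a set $\mathcal N$ of odd primes of positive density with the following property. For every $k_0$ and almost all $N\in\mathcal N$, there are $k>k_0$ and a Galois extension $L/K$ with*
$$\mathrm{Gal}(L/K)\cong\mathrm{PSL}(n,\mathbb F_{p^k})$$
*that is unramified outside $N$ and has inertia groups of order at most $2$. In particular,*
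$$e\big(K,\mathrm{PSL}(n,\mathbb F_{p^k})\big)\le2$$
*for infinitely many $k$.*

*Proof.* Let $\mathcal N$ be the set of norms of the primes in $\mathcal P$. We may assume that $p^{k_0}>[K:F]$.

We first bound the order of $\det\bar\rho$ for $\pi\in\Pi_w$. The character $(\det\bar\rho)^2$ is unramified outside $S$. It is tame at every prime of $S$; above $p$ this is because its order is prime to $p$. So it factors through a fixed ray class group. Hence the order of $\det\bar\rho$ divides an integer $e_1$ that is independent of $w$ and $\pi$.

Put $e_2=\prod_{k\le k_0}|\mathrm{PGL}(n,\mathbb F_{p^k})|$ and $e=ne_1e_2$. Suppose that $k\le k_0$ in (8.2). Then the $e_2$-th power of each element of $\Gamma$ is a scalar $z$ with $z^{ne_1}=1$. So $\Gamma$ has exponent dividing $e$. By lemma 5.1 c), every $\alpha\in A_w$ coming from $\pi$ satisfies $\bar\alpha^e=1$.

By lemma 8.2 and proposition 6.1, it follows that for almost all $w\in\mathcal P$ there is some $\pi\in\Pi_w$ with $k>k_0$. Let $L$ be the field cut out by $\mathbb P(\bar\rho)|_{G_K}$ for this $\pi$.

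By section 8.4 and condition 3, $\psi$ is trivial on $G_K$. So $\mathrm{Gal}(L/K)$ is a normal subgroup of the simple group $\mathrm{PSL}(n,\mathbb F_{p^k})$. It is nontrivial because $|\mathbb P(\Gamma)|>[K:F]$. Hence it is the whole group.

The extension $L/K$ is unramified above $\mathfrak p_1$ and $\mathfrak p_2$ by lemma 5.2 and condition 1. The same holds above $\mathfrak p_1^c$ and $\mathfrak p_2^c$, because $\mathbb P(\bar\rho^c)\cong\mathbb P(\bar\rho^\vee)$. It is unramified above the other primes of $S$ by the table in section 8.3, condition 2 and Abhyankar's lemma. The field $K$ is totally imaginary. Only the primes above $w$ and $w^c$ remain, and there inertia has order at most $2$. ∎

**Corollary 8.4** *For infinitely many $k$, the group $\mathrm{PSL}(n,\mathbb F_{p^k})$ is the Galois group of an unramified extension of each of infinitely many quadratic extensions of $K$. Given $k_0$, the field $K(\sqrt d)$ has such an extension with $k>k_0$ for almost all squarefree integers $d$.*

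*Proof.* Take $N$ and $L$ as in the theorem, with $N$ unramified in $K$. If $d$ is squarefree and divisible by $N$, every prime of $K$ above $N$ ramifies in $K(\sqrt d)$. By Abhyankar's lemma, $L(\sqrt d)/K(\sqrt d)$ is unramified. Its group is still $\mathrm{PSL}(n,\mathbb F_{p^k})$, which has no subgroup of index $2$. As in corollary 7.2, almost all squarefree $d$ are divisible by such a prime $N$. ∎

## 9 Final comments

These results do not answer Question 1.1 over $\mathbb Q$ for the groups considered. They give the bound predicted by that question, and by Question 2 of [K-N-S], over a base field that does not depend on $k$.

For $\mathrm{SL}(2,\mathbb F_{2^k})$, the remaining gap lies entirely at the prime $2$. The fields $L/\mathbb Q$ of theorem 7.1 have ramification index at most $4$ there. An index of at most $2$ would give an unramified extension of a quadratic field, but our argument does not produce forms with that property.

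As in [Wi] and [K-L-S], we obtain infinitely many exponents $k$ without being able to prescribe them.
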